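\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amscd,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=red]{hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\nr}{{\mathrm{nr}}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\iso}{\xrightarrow{\sim}}
\renewcommand{\phi}{\varphi}
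\renewcommand{\epsilon}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{qn}[thm]{Question}

\begin{document}

\title{One-cycles on abelian varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the strong integral Tate conjecture for $1$-cycles on abelian varieties over a finite field, at every odd prime different from the characteristic $p$. Over $\bar\F_p$ we obtain all primes $l\ne p$; hence, for $p>2$, every smooth cubic threefold over $\bar\F_p$ has a decomposition of the diagonal. The cycles are found on quotients of squares of curves, by monodromy and Chebotarev's theorem.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be a finite field of characteristic $p$, let $l\ne p$ be a prime, and let $Y$ be a smooth projective $k$-variety of dimension $g$. In its strong form, the integral Tate conjecture for $1$-cycles asks for the surjectivity of the cycle class map
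\begin{equation}\label{strong}
CH_1(Y)\otimes\Z_l\to H^{2g-2}(Y,\Z_l(g-1)),
\end{equation}
see \cite{cts}. A weaker form asks the same of
\begin{equation}\label{weak}
CH_1(\bar Y)\otimes\Z_l\to \bigcup_{k'}H^{2g-2}(\bar Y,\Z_l(g-1))^{\Gal(\bar k/k')},
\end{equation}
where $\bar Y=Y\otimes_k\bar k$ and $k'$ runs through the finite extensions of $k$. In \cite{schoen1}, Chad Schoen proved that \eqref{weak} is always surjective, provided the Tate conjecture holds for all surfaces over finite fields.

For abelian varieties, the complex analogue is false. Philip Engel, Olivier de Gaay Fortman and Stefan Schreieder showed in \cite{egs} that the minimal class $\theta^{g-1}/(g-1)!$ of a very general principally polarised abelian variety of dimension $g\ge4$ is not algebraic. They also showed that a very general cubic threefold has no decomposition of the diagonal.

On the positive side, \eqref{weak} is surjective for abelian threefolds by Totaro \cite{totaro}. Beckmann and de Gaay Fortman \cite{bg} proved it for products of Jacobians, for principally polarised abelian varieties when $l>(g-1)!$, and on a Zariski dense subset of their moduli space. Following Voisin \cite{voisin-ab}, Scavia and Suzuki related the problem over $k$ to direct summands of Jacobians in \cite{ss1}, where the general case is left open.

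Much less is known about \eqref{strong}, whose target contains a finite group of geometrically trivial classes. Building on \cite{schoen2}, Scavia and Suzuki \cite{ss2} recently proved its surjectivity for the cube of the Fermat cubic curve (with $l>3$ if $p\equiv1\bmod 3$). They also treated liftable varieties for $p>2$ and almost all $l$, assuming the Tate conjecture for surfaces. Our main result is unconditional.

\begin{thm}\label{main} Let $A$ be an abelian variety of dimension $g$ over $k$.\\
a) If $l$ is odd, the map $CH_1(A)\otimes\Z_l\to H^{2g-2}(A,\Z_l(g-1))$ is surjective.\\
b) If $l=2$, every element of $H^{2g-2}(A,\Z_l(g-1))$ becomes the class of an element of $CH_1(A_{k'})\otimes\Z_l$ over some finite extension $k'/k$.
\end{thm}

We do not know whether one can take $k'=k$ in b). Over the algebraic closure the distinction disappears:

\begin{cor}\label{c1} Let $A$ be an abelian variety of dimension $g$ over $\bar\F_p$.\\
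a) For every $l\ne p$, the map \eqref{weak} is surjective. In particular, the minimal class of any principal polarisation of $A$ comes from $CH_1(A)\otimes\Z_l$.\\
b) For every $l\ne p$, the Abel-Jacobi map from the kernel of \eqref{weak} to the group $H^{2g-3}(A,\Q_l/\Z_l(g-1))$ is surjective.\\
c) Multiplication by some power of $p$ on $A$ factors through a product of Jacobians.
\end{cor}

Part c) was deduced from the Tate conjecture for surfaces in \cite{ss1}. The next statement was predicted on the same grounds by Mboro \cite{mboro}, who extended a criterion of Voisin \cite{voisin-cubic} to positive characteristic. It depends on the prime $l=2$.

\begin{cor}\label{c2} If $p>2$, every smooth cubic threefold over $\bar\F_p$ has a Chow-theoretic decomposition of the diagonal; that is, its group $CH_0$ is universally trivial.
\end{cor}

Colliot-Th\'el\`ene and Kahn asked whether unramified cohomology of degree $3$ vanishes for all threefolds over a finite field \cite[Question 5.4]{ctk}. Products of three elliptic curves have long been candidates for a counterexample, see the introduction of \cite{ss2}. At odd primes they give none:

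\begin{cor}\label{c3} Suppose $l$ odd. Let $Y$ be a product of abelian varieties and smooth projective geometrically connected curves over $k$.\\
a) The map \eqref{strong} is surjective.\\
b) If $\dim Y=3$, then $H^3_\nr(Y,\Q_l/\Z_l(2))=0$.
\end{cor}

By \cite[Prop. 3.2]{ct}, part a) also gives the $l$-primary form of Colliot-Th\'el\`ene's local-global conjecture for zero-cycles on $Y_{k(B)}$, for any such curve $B$.

\subsection*{The method} As in \cite{schoen1,schoen2}, we map a family of surfaces to $A$ and use Chebotarev's theorem to find a member carrying a suitable Tate class. The new point is that all our surfaces are dominated by products of curves, so that their Tate classes are known to be algebraic.

Let $D\subset A$ be a complete intersection curve, let $C$ be its inverse image under multiplication by a large power $m$ of $l$, and let $G=A[m]$. The difference map factors through
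\[f:S=(C\times C)/G\to A.\]
The part of $H_2(S)$ coming from $H_1(C)\otimes H_1(C)$ is, rationally, the algebra of $G$-linear endomorphisms of $H_1(C)$. Polynomials in a suitable power of Frobenius therefore give Tate classes on $S$. We construct an integral class with the desired image in $A$ (\S\ref{s-section}), and approximate it by such Tate classes (\S\ref{s-surface}). Multiplication by $m$ supplies the divisibility needed to kill the cocycles which obstruct the construction.

Both steps use the monodromy of $H_1(C)$, computed in \S\ref{s-mono}. There we view $H_1(C)$ as a skew-hermitian module over the group ring, as in Looijenga's work on Prym representations \cite{looijenga}. The use of configurations of vanishing cycles to get integral monodromy follows Janssen \cite{janssen} and Beauville \cite{beauville}.

\section{Homology of abelian varieties}\label{s-hom}

We write $F$ for the arithmetic Frobenius of $k$, and $V_\Q$ for $V\otimes\Q$. If $Y$ is smooth and projective of pure dimension $r$ over a field, we put $H_i(Y)=H^{2r-i}(\bar Y,\Z_l(r))$. A morphism $f:Y\to Y'$ has relative homology groups $H_i(f)$, which fit in the usual long exact sequence; we write them $H_i(Y',Y)$ if $f$ is an inclusion. A class in $H_2(Y)(-1)$ or in the target of \eqref{strong} is \emph{algebraic} if it comes from $CH_1(Y)\otimes\Z_l$. Taking norms shows that a class over $k$ is algebraic as soon as it becomes so over an extension of degree prime to $l$.

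\begin{lemma}[Tate]\label{tate} Let $S$ be a smooth projective surface over a finite field, dominated by a product of two curves. Then every Galois invariant element of $H_2(S)(-1)$ is algebraic.
\end{lemma}

\begin{proof} The Tate conjecture for divisors holds on products of curves \cite[Th. 4]{tate1} and descends along dominant maps \cite[Th. 5.2]{tate3}. It implies its integral form by \cite[Th. 5.2]{tate2}.
\end{proof}

Let $A$ be an abelian $k$-variety of dimension $g$, and let $T=H_1(A)$ be its Tate module. The Pontryagin product identifies $H_i(A)$ with $\Lambda^iT$, on which the multiplication map $m_A$ acts by $m^i$. Setting $M=\Lambda^3T(-1)$, we have the Hochschild-Serre exact sequence
\begin{equation}\label{hs}
0\to H^1(k,M)\to H^{2g-2}(A,\Z_l(g-1))\to \Lambda^2T(-1)^F\to0.
\end{equation}
If a Galois lattice $V$ is pure of nonzero weight, the group
\begin{equation}\label{h1}
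H^1(k,V)\simeq V/(F-1)V\simeq(V\otimes\Q_l/\Z_l)^F
\end{equation}
is finite. We shall use these identifications freely.

Suppose that $g\ge2$ and that $A$ has a principal polarisation $\theta$, with Weil pairing $e:T\times T\to\Z_l(1)$. Adjoints are denoted by $\dagger$. The rule $x\otimes y\mapsto e(-,y)x$ identifies $(T\otimes T)(-1)$ with $\End(T)$; let $\tau_\alpha$ be the tensor corresponding to $\alpha\in\End(T)$. We embed $\Lambda^2T(-1)$ in $\End(T)$ by $x\wedge y\mapsto x\otimes y-y\otimes x$. The exterior product then sends $\tau_\alpha$ to $\alpha+\alpha^\dagger$.

Let $z\in\Lambda^2T(-1)$ correspond to the identity of $T$. Up to sign, it is the minimal class. If a morphism from a smooth projective curve $B$ to $A$ induces $\phi_B:H_1(B)\to T$, the class of $B$ is $\pm\phi_B\phi_B^\dagger$. A symplectic basis shows that $z\wedge-:T\to M$ is injective modulo $l$, so that
\[\bar M=M/(z\wedge T)\]
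is torsion-free. Part a) of the next lemma is contained in \cite{bg,ss1}.

\begin{lemma}\label{minimal} Suppose that $z$ is algebraic. Then\\
a) every element of $\Lambda^2T(-1)^F$ is algebraic;\\
b) every element of the kernel of $H^1(k,M)\to H^1(k,\bar M)$ is algebraic.
\end{lemma}

\begin{proof} a) We have $1_T=\sum n_i\phi_{B_i}\phi_{B_i}^\dagger$ with $n_i\in\Z_l$. Hence, for $B=\coprod B_i$, the map $H_1(B)\to T$ has an equivariant section. The group $H_2(\Sym^2B)$ is torsion-free, so the skew-symmetric map $H_1(B)^{\otimes2}\to H_2(\Sym^2B)$ factors through $\Lambda^2H_1(B)$. Thus the map $H_2(\Sym^2B)\to\Lambda^2T$ induced by the sum has an equivariant section, and Lemma \ref{tate} applies.

b) This kernel is $z\wedge H^1(k,T)$. By Lang's theorem $H^1(k,T)=A(k)\otimes\Z_l$, which consists of classes of zero-cycles. Take their Pontryagin products with a cycle of class $z$.
\end{proof}

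\begin{lemma}\label{reduction} It suffices to prove Theorem \ref{main} when $g\ge3$ and $A$ has a principal polarisation $\theta$ and an automorphism $\omega$ preserving $\theta$, with $1+\omega+\omega^2=0$.
\end{lemma}

\begin{proof} The theorem passes to direct factors. The variety $B=(A\times\hat A)^4$ has a principal polarisation by Zarhin's trick \cite[Rem. 16.12]{milne}. The lattice $E_8$ is positive definite and unimodular, and has an isometry $\omega$ with $1+\omega+\omega^2=0$. Replace $A$ by $B\otimes E_8\simeq B^8$.
\end{proof}

\emph{Until the end of \S\ref{s-proof}, $(A,\theta,\omega)$ is as in Lemma \ref{reduction}.}

\section{A family of coverings}\label{s-family}

\subsection{The curves} Let $\sO(1)$ be the cube of the pull-back of the Poincar\'e bundle by $(1,\theta):A\to A\times\hat A$. It is very ample, of class $6\theta$. After an extension of $k$ of degree prime to $l$, we may choose a smooth surface $X\subset A$ cut out by $g-2$ hyperplanes.

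Let $d$ be the largest power of $l$ dividing $6^{g-1}(g-1)!$. Let $c$ be a power of $l$ which kills the cokernels of $F-1$ on
\begin{equation}\label{defc}
\Hom(T,\Lambda^2T)\quad\text{and}\quad\Hom(T\otimes T,\Lambda^2T(1)).
\end{equation}
It exists because these lattices have weights $-1$ and $-2$. We set
\[m_0=lcd,\qquad m=m_0^2,\qquad n=m/d=lcm_0,\qquad G=A[m].\]
We also write $G$ for the group $T/mT$ of geometric points.

Finally, let $\nu$ be an integer prime to $l$, sufficiently large in terms of all previous choices. Let $U\subset|\sO_X(\nu)|$ be the open set of smooth curves, let $D$ be its generic member, and let $C=m_A^{-1}(D)$. By the weak Lefschetz theorem both curves are geometrically connected, and the maps induced by their inclusions in $A$,
\[\phi:H:=H_1(C)\to T,\qquad\phi_D:H_1(D)\to T,\]
are surjective. Let $\pi:C\to D$ be the $G$-covering induced by $m_A$. Then $\phi_D\pi_*=m\phi$. We put $K=\Ker\phi$; it contains $\Ker\pi_*$.

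These curves extend to smooth projective families over $U$, so $\pi_1(U)$ acts on their homology. Let $\Pi$ be the image of $\pi_1(U)$ in $GL(H)\times\Gal(\bar k/k)$. The projection $\Pi\to\Gal(\bar k/k)=\hat\Z$ is surjective; we call it the \emph{degree}. Its kernel $\Gamma\subset GL(H)$ is the geometric monodromy group.

Let $R=\Z_l[G]$, with augmentation ideal $I$ and involution $\bar\zeta=\zeta^{-1}$ for $\zeta\in G$. It is a complete local ring. We have $I/I^2\simeq G$, hence $mI\subset I^2$. The action of $\Pi$ on the $R$-module $H$ is semilinear, and that of $\Gamma$ is linear.

\begin{lemma}\label{split} There are an equivariant map $s:T\to H_1(D)$ and a nonzero $c_0\in\Z_l$ such that $\phi_Ds=d$, $s(T)$ is orthogonal to $\Ker\phi_D$, and $s(x)\cdot s(y)=c_0e(x,y)$.
\end{lemma}

\begin{proof} The class of $D$ is $\nu(6\theta)^{g-1}$, so $\phi_D\phi_D^\dagger=\pm\nu6^{g-1}(g-1)!$. Multiply $\phi_D^\dagger$ by a suitable unit of $\Z_l$.
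\end{proof}

\begin{lemma}\label{kappa} We have $\pi_*K=\Ker\phi_D$, and an equivariant isomorphism
\[\kappa:\Ker\pi_*/IK\iso\Xi:=m^{-2}\Lambda^2T/\bigl(\Lambda^2T+m^{-2}H_2(D)\bigr).\]
\end{lemma}

\begin{proof} The $G$-covering of pairs $m_A:(A,C)\to(A,D)$ gives a commutative diagram with exact rows
\[\begin{CD}
@. \Lambda^2T@>>>H_2(A,C)@>>>K@>>>0\\
@. @V{m^2}VV @VVV @V{\pi_*}VV\\
0@>>>\Lambda^2T/H_2(D)@>>>H_2(A,D)@>>>\Ker\phi_D@>>>0.
\end{CD}\]
Since $H_i(A,C)=0$ for $i\le1$, we have $H_2(A,D)=H_2(A,C)_G$. So the middle map is surjective, with kernel $IH_2(A,C)$. Apply the snake lemma, and let $\kappa$ be $m^{-2}$ times the connecting map.
\end{proof}

\subsection{The skew-hermitian form} For $x,y\in H$, put
\[\la x,y\ra=\sum_{\zeta\in G}(x\cdot\zeta y)\,\zeta\in R(1).\]
This form is $\Pi$-equivariant and $R$-linear in $x$, and $\la y,x\ra=-\overline{\la x,y\ra}$. Its augmentation is $\pi_*x\cdot\pi_*y$. We fix a generator of $\Z_l(1)$, so that twists only serve to record Galois actions.

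We call $a\in K$ \emph{isotropic} if $\la a,a\ra=0$, and \emph{unimodular} if $\la K,a\ra=R$. A \emph{frame of size $r$} is a family $a_1,b_1,\dots,a_r,b_r$ in $K$ with
\[\la a_i,a_j\ra=\la b_i,b_j\ra=0,\qquad\la b_i,a_j\ra=\delta_{ij}.\]
It spans a free orthogonal direct summand of $H$.

\begin{lemma}\label{skew} If $\lambda\in R$ and $\bar\lambda=-\lambda$, then $\lambda=\mu-\bar\mu$ for some $\mu\in I$. If $\lambda\in I^2$, one can take $\mu\in I^2$.
\end{lemma}

\begin{proof} The element $\lambda$ is a linear combination of the $\zeta-\zeta^{-1}$, whence the first claim. Write $\mu\equiv\zeta-1\bmod I^2$. If $\lambda\in I^2$, then $\zeta^2=1$, and we may replace $\mu$ by $\mu-(\zeta-1)$.
\end{proof}

\begin{lemma}\label{room} Let $r,r'\le16g|G|$. Any $r'$ elements of $H$ are orthogonal to some frame of size $r$.
\end{lemma}

\begin{proof} Let $K_1$ be their orthogonal in $K$. As $K/K_1$ embeds in $R^{r'}$, the image of $K_1$ in $H_1(D)/l$ has codimension at most $2g+r'|G|$. The genus of $D$ tends to infinity with $\nu$. So we may assume that the form on $K_1$ has rank at least $2r$ modulo the maximal ideal of $R$.

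Choose $x,y\in K_1$ with $\la y,x\ra=1$. Write $\la x,x\ra=\mu-\bar\mu$ and $\la y,y\ra=\mu'-\bar\mu'$ with $\mu,\mu'\in I$. The equation $\lambda=-\mu-\lambda\bar\lambda\mu'$ has a solution in $I$, by iteration, and $a=x+\lambda y$ is isotropic. Rescale $y$ so that $\la y,a\ra=1$, and write $\la y,y\ra=\mu''-\bar\mu''$. Then $(a,y+\mu''a)$ is a frame of size $1$. Pass to its orthogonal in $K_1$ and continue.
\end{proof}

\section{Monodromy}\label{s-mono}

Let $a\in K$ be isotropic. For $v\in K\cap a^\perp$ and $\lambda\in R$ with $\lambda-\bar\lambda=\la v,v\ra$, the \emph{Eichler transformation}
\[E(a,v,\lambda):x\mapsto x+\la x,a\ra v+\la x,v\ra a+\lambda\la x,a\ra a\]
is a unipotent isometry of $H$. One has
\begin{equation}\label{heis}
E(a,v,\lambda)E(a,v',\lambda')=E(a,v+v',\lambda+\lambda'+\la v',v\ra).
\end{equation}
These transformations form a group $\sH_a$, which does not change when $a$ is multiplied by a unit.

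Suppose $a$ unimodular. Then $E(a,v,\lambda)\mapsto v$ maps $\sH_a$ onto $(K\cap a^\perp)/Ra$, with kernel $\{E(a,0,\lambda)\mid\bar\lambda=\lambda\}$. Moreover, $\sH_a$ is transitive on the isotropic $b\in K$ with $\la b,a\ra=1$. Indeed, given one of them, any other is $b+v+\lambda a$ with $v$ orthogonal to $a$ and $b$, and its isotropy means that $\lambda-\bar\lambda=\la v,v\ra$.

\begin{prop}\label{mono} Let $a\in K$ be isotropic and unimodular.\\
a) If $l$ is odd, then $\sH_a\subset\Gamma$.\\
b) For any $l$, the $\Q_l$-Lie algebra $\Lie\Gamma$ contains $\log\sH_a$.
\end{prop}

\begin{proof} There are four steps.

\subsubsection*{Step 1: reduction to $\C$} The pair $(\bar A,\theta)$ lifts to the Witt ring of $\bar k$ \cite[Th. 2.4.1]{oort}. So do $\sO(1)$, $\bar X$ and, as $\nu$ is large, all sections of $\sO_{\bar X}(\nu)$. Choose a Lefschetz pencil in $|\sO_{\bar X}(\nu)|$ \cite[XVII, 2.5]{sga7} and lift it. A node of a curve has invertible Hessian in every characteristic. Hence the critical scheme of the lifted pencil is finite \'etale over the Witt ring and embeds in $\mathbf P^1$, and the generic fibre is again a Lefschetz pencil.

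The local system with fibre $H$ is tame along the critical values, by Abhyankar's lemma. Its geometric monodromy group is therefore the same on the special and generic fibres \cite[XIII, \S2]{sga1}. Over $\C$, the fundamental group of the smooth part of a Lefschetz pencil surjects onto that of $U$ \cite[Th. 3.22]{voisin-book}. We may thus work over $\C$, with $\Gamma$ replaced by the closure of the topological monodromy group.

\subsubsection*{Step 2: vanishing cycles} Let $\tilde X=m_A^{-1}(X)$, a connected surface. For $r=1,2$, consider the tuples $(D_0,x_1,\dots,x_r)$, where $D_0\in|\sO_X(\nu)|$ has exactly $r$ singular points, all nodes, and these are the images of $x_1,\dots,x_r\in\tilde X$. For $\nu$ large, they form a nonempty Zariski open subset of a projective bundle over an open subset of $\tilde X^r$, hence a connected manifold. The discriminant has normal crossings at such a $D_0$.

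A tuple and a path from the base point to $D_0$ define vanishing cycles $a_1,\dots,a_r\in K$, up to sign, attached to the nodes $x_i$ of $m_A^{-1}(D_0)$. Let $\Delta_r\subset K^r$ be the set of all families so obtained. By connectedness, \emph{any two elements of $\Delta_r$ are conjugate under $\Gamma$, up to signs}. The $G$-translates of the $a_i$ are represented by disjoint circles, so $\la a_i,a_j\ra=0$. The Picard-Lefschetz formula gives $T_a:=E(a,0,1)\in\Gamma$ for $a\in\Delta_1$. We claim that, over $\Z_l$:
\begin{itemize}
\item[(A)] $\Delta_1$ spans $K$;
\item[(B)] for $a\in\Delta_1$, the $a'$ with $(a,a')\in\Delta_2$ span $(K\cap a^\perp)/Ra$.
\end{itemize}

By Lefschetz theory, the kernel of $\pi_1(D)\to\pi_1(X)=\pi_1(A)$ is generated by the conjugates of the vanishing loops of a pencil. It is also the kernel of $\pi_1(C)\to\pi_1(A)$, so its image in $H$ spans $K$. This proves (A).

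For (B), let $a$ come from $(D_0,x_1)$, and let $C'$ be the normalisation of $m_A^{-1}(D_0)$. Then $a^\perp/Ra=H_1(C')$, so $(K\cap a^\perp)/Ra$ is the kernel of $H_1(C')\to T$. Blow up $X$ at the node of $D_0$, with exceptional curve $E_0$. The strict transform of $D_0$ is a smooth member of the very ample system $|\sO(\nu)(-2E_0)|$. A general pencil through it is Lefschetz. Its singular members are transverse to $E_0$, so they come from curves on $X$ with two nodes. Choose the vanishing paths so as to avoid the members tangent to $E_0$. The vanishing cycles in $H_1(C')$ are then images of elements $a'$ as in (B), and the proof of (A) applies.

\subsubsection*{Step 3: the case $a\in\Delta_1$} For $\nu$ large, some member of $|\sO_X(\nu)|$ has a tacnode as its only singularity, and the linear system induces a versal deformation of it. The Milnor fibre lifts to $|G|$ disjoint copies in $\tilde X$. The Dynkin diagram $A_3$ thus gives $a,b,a'\in\Delta_1$ with
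\[(a,a')\in\Delta_2,\qquad\la b,a\ra=\la b,a'\ra=1.\]
The element $(T_aT_b)^3$ acts by $-1$ on $Ra+Rb$ and trivially on its orthogonal, which contains $a'-a$. It therefore sends $a'$ to $a'-2a$, and $\Gamma$ contains
\[T_{a'-2a}T_{a'}^{-1}=E(a,-2a',4).\]

Now let $a\in\Delta_1$ be arbitrary. By conjugacy there is $b\in\Delta_1$ with $\la b,a\ra=1$, so $a$ is unimodular. By conjugacy and (B), the image of $\Gamma\cap\sH_a$ in $(K\cap a^\perp)/Ra$ contains all multiples of $2$. By \eqref{heis}, the commutator of two elements of $\sH_a$ with images $v,v'$ is $E(a,0,\mu+\bar\mu)$, where $\mu=\la v',v\ra$. Using a frame of size $1$ orthogonal to $a$, we get $E(a,0,8\lambda)\in\Gamma$ whenever $\bar\lambda=\lambda$. So $\Gamma\cap\sH_a$ has finite index in $\sH_a$, and is all of $\sH_a$ if $l$ is odd. This proves a) and b) for $a\in\Delta_1$. Note that b) implies that $\sH_a$ normalises $\Lie\Gamma$.

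\subsubsection*{Step 4: the general case} Let $x\in K$ be isotropic and unimodular. By (A), and since $R$ is local, $\la x,a\ra$ is a unit for some $a\in\Delta_1$. We may rescale $x$ so that this unit is $1$. With $b$ as above, $x=\sigma b$ for some $\sigma\in\sH_a$. Then $\sH_x=\sigma\sH_b\sigma^{-1}$, and we conclude by Step 3.
\end{proof}

Let $\sE$ be the group generated by the $\sH_a$ of Proposition \ref{mono}. The formula for $E(a,v,\lambda)$ shows that
\begin{equation}\label{trivial}
\sigma x\equiv x\bmod IK\quad\text{if }\sigma\in\sE\text{ and }\la x,K\ra\subset I.
\end{equation}

\begin{cor}\label{frames} a) The group $\sE$ is transitive on the frames of any given size $r\le4g|G|$. It is contained in $\Gamma$ if $l$ is odd.\\
b) If $x\in K_\Q$ and $\la x,x\ra=0$, then $N_x:=\la-,x\ra x$ belongs to $\Lie\Gamma$.
\end{cor}

\begin{proof} a) By Lemma \ref{room}, two frames are orthogonal to a third. So it suffices to treat two mutually orthogonal frames. They span a symplectic lattice $\Z^{4r}$, and an element of $Sp_{4r}(\Z)$ exchanges them. This group is generated by the transvections $E(x,0,1)$ with $x\in\Z^{4r}$ primitive.

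b) We may assume $x\in K$. Choose a frame $(a,b)$ orthogonal to $x$. Then $a$ and $a\pm x$ are isotropic and unimodular, and $2N_x=N_{a+x}+N_{a-x}-2N_a$.
\end{proof}

\section{An equivariant section}\label{s-section}

Fix an element
\[\psi\in\Hom(T,\Lambda^2T\otimes\Q_l/\Z_l)^F.\]
By \eqref{h1} it is killed by $c$, so it induces a map $T\to(m^2/c)\Xi$, also denoted by $\psi$. Let $\eta=|G|-\sum_{\zeta\in G}\zeta\in I$ and $c_1=n^2c_0$. On $N=T\oplus T$, consider the $F$-equivariant skew-hermitian form with values in $R(1)$
\[Q((x_1,x_2),(y_1,y_2))=c_1\bigl(e(x_1,y_1)+\eta^2e(x_2,y_2)\bigr).\]

\begin{thm}\label{section} There is a $\Z_l$-linear map $u=(u_1,u_2):N\to H$ such that\\
a) $\pi_*u_1=ns$, $\pi_*u_2=0$ and $\kappa u_2=\psi$; in particular, $\phi u_1=1_T$;\\
b) $\la ux,uy\ra=Q(x,y)$ for all $x,y\in N$;\\
c) if $l$ is odd, $\gamma u=uF$ for some $\gamma\in\Pi$ of degree $1$.
\end{thm}

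\begin{proof} Property a) depends only on $u$ modulo $IK$. We first obtain it, and then correct $u$ within its class. Let $\gamma\in\Pi$ be any element of degree $1$, and put $J=m_0I+I^2$.

\subsubsection*{Step 1: a first approximation} We construct $u^0$ satisfying a) and
\begin{equation}\label{approx}
\gamma u^0F^{-1}\equiv u^0\bmod IK,\qquad\la u^0N,K\ra\subset J,\qquad Q^0\equiv Q\bmod I^2,
\end{equation}
where $Q^0(x,y)=\la u^0x,u^0y\ra$.

Let $\Phi$ be the geometric pro-$l$ fundamental group of $D$. Let $\Phi_0$ and $\Phi_1$ be the inverse images of $0$ and $mT$ under $\Phi\to T$. Then $H$ is the abelianisation of $\Phi_1$. The images of $\Phi_0$, $[\Phi,\Phi_0]$ and $[\Phi,\Phi]$ in $H$ are $K$, $IK$ and $\Ker\pi_*$. Choose a basis $(t_i)$ of $T$ and lifts $x_i\in\Phi$ of the $s(t_i)$. Let $v_i\in H$ be the class of $x_i^n\in\Phi_1$, and define $v:T\to H$ by $v(t_i)=v_i$. Then $\pi_*v=ns$.

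In $\Phi/[\Phi,\Phi_0]$ commutators are central, so $(xy)^n=x^ny^n[y,x]^{n(n-1)/2}$. Now $cm_0$ divides $n$ and $n(n-1)/2$. Taking the $n$-th power of a lift therefore gives a well-defined homomorphism
\[s(T)\to H/(IK+cm_0\Ker\pi_*).\]
It is equivariant, because $\gamma$ is induced by an automorphism of $\Phi$. Hence $\kappa\circ(\gamma vF^{-1}-v)$ takes values in $cm_0\Xi$. The Galois module $\Xi$ is a quotient of $\Lambda^2T$. By the choice of $c$ and Lemma \ref{kappa}, there is thus a map $v':T\to m_0\Ker\pi_*$ such that $u^0_1=v-v'$ satisfies the first congruence of \eqref{approx}. Let $u^0_2:T\to m_0\Ker\pi_*$ be any lift of $\psi$. It satisfies the same congruence, since $\psi$ is equivariant.

It remains to estimate the pairings. The image $\zeta_i$ of $x_i$ in $G$ is the class of $dt_i$, so the $\zeta_i$ generate independent cyclic subgroups of order $n$. Put $\mathfrak a=m_0R+I^2$ and
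\[\Sigma_i=1+\zeta_i+\dots+\zeta_i^{n-1}\equiv n+\tbinom n2(\zeta_i-1)\bmod I^2.\]
Then $\Sigma_i\in\mathfrak a$. The element $v_i$ is the transfer of the class of $x_i$ along the covering $C\to C/\zeta_i$, which has degree $n$. In particular $\zeta_i$ fixes $v_i$. It follows that $\la v_i,H\ra\subset\Sigma_iR$, and that $\la v_i,v_j\ra\in\Sigma_i\Sigma_jR$ for $i\ne j$. The intersection number of two transfers is divisible by $n$, so also $\la v_i,v_i\ra\in n\Sigma_iR$.

Since $u^0N\subset\sum\Z_lv_i+m_0H$, we obtain
\[\la u^0N,H\ra\subset\mathfrak a,\qquad\la u^0N,u^0N\ra\subset\mathfrak a^2\subset mR+I^2\subset\Z_l+I^2.\]
By Lemma \ref{split}, $\la u^0N,K\ra$ has augmentation $0$, so it lies in $\mathfrak a\cap I=J$. By the same lemma, $Q^0$ and $Q$ have the same augmentation. This proves \eqref{approx}.

\subsubsection*{Step 2: correcting the form} Let $\sA=R\otimes_{\Z_l}\Hom(N,I(1))$. This is a free $R$-module of rank less than $4g|G|$, with a semilinear action of $F$ and an equivariant $R$-linear surjection $\chi:\sA\to\Hom(N,I(1))$. Let $\sB$ be the module of antilinear maps $\sA\to R(1)$. The module $P=\sA\oplus\sB$ has an $F$-equivariant skew-hermitian form, which vanishes on $\sA$ and on $\sB$ and is given by evaluation on $\sB\times\sA$. The formula
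\[\la a,b(x)\ra=\chi(a)(x)\qquad(a\in\sA,\ x\in N)\]
defines an $F$-equivariant map $b:N\to I\sB$. Fix a basis $(a_j)$ of $\sA$ and put $\chi_j=\chi(a_j)$. The $\chi_j$ generate the $R$-module $\Hom(N,I)$, and so do the maps $\la b(-),a_j\ra=-\bar\chi_j$.

By Lemma \ref{room}, we may embed $P$ isometrically in $K$. Write $H=H_0\perp P$ and $K=K_0\perp P$. The component of $u^0$ on $P$ has values in $JP$. Removing it preserves a) and \eqref{approx}, so we may assume $u^0N\subset H_0$. We shall take
\[u=u^0+b+y,\qquad y\in\Hom(N,I\sA).\]

Write $y=\sum_jy_ja_j$, and put
\[B_y=\sum_jy_j\otimes\chi_j\in\sY:=\Hom(N\otimes N,I\otimes_RI(1)).\]
The map $y\mapsto B_y$ is independent of the basis, $F$-equivariant and surjective. Let $*$ be the involution of $\sY$ which exchanges the two factors $N$ and acts on $I\otimes_RI$ by $\lambda\otimes\lambda'\mapsto\bar\lambda'\otimes\bar\lambda$. Put $\Psi(y)=B_y-B_y^*$, and let $\Psi_1(y)$ be its image under the multiplication $I\otimes_RI\to I^2$. Then
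\[\la ux,ux'\ra=Q^0(x,x')+\la yx,bx'\ra+\la bx,yx'\ra=(Q^0+\Psi_1(y))(x,x').\]
Every skew-hermitian form on $N$ with values in $I^2$ is of the form $\Psi_1(y)$: take a basis of $N$, and use Lemma \ref{skew} for the diagonal entries. So we can solve
\begin{equation}\label{psi1}
\Psi_1(y)=Q-Q^0.
\end{equation}
This gives a) and b), and finishes the proof if $l=2$.

\subsubsection*{Step 3: the defect of equivariance} Suppose now $l$ odd. If $\iota:P\to K$ is the inclusion, then $\gamma\iota F^{-1}$ is another $R$-linear isometric embedding. By Corollary \ref{frames} a), we may multiply $\gamma$ by an element of $\sE$ so that it acts on $P$ by $F$. It then preserves $H_0$. By \eqref{trivial}, \eqref{approx} still holds.

For any hermitian matrix $(\lambda_{ij})$, the map
\begin{equation}\label{central}
x\mapsto x+\sum_{i,j}\la x,a_i\ra\lambda_{ij}a_j
\end{equation}
belongs to $\sE$. Indeed, it is the product of the $E(a_i,0,\lambda_{ii})$ and of the $E(a_i,\lambda_{ij}a_j,0)$ for $i<j$.

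Put $u^1=\gamma u^0F^{-1}$. Then $u^0-u^1$ takes values in $IK_0$, so there are $w_j\in K_0$ with $u^0-u^1=\sum_j\la b(-),a_j\ra w_j$. Put
\[Z=\sum_j\bigl(\la-,a_j\ra w_j+\la-,w_j\ra a_j\bigr),\qquad\sigma=1+Z+\tfrac12Z^2.\]
The operator $Z$ is skew-adjoint and $Z^3=0$. The isometry $\sigma$ differs from $\prod_jE(a_j,w_j,\frac12\la w_j,w_j\ra)$ by a map \eqref{central}, so $\sigma\in\sE$. Since $Zb=u^0-u^1$ and $Z\sA=0$, we find
\begin{equation}\label{defect}
\sigma\gamma uF^{-1}=u+y',\qquad y'=(F-1)y+y_0,\qquad y_0=\tfrac12Z(u^0+u^1).
\end{equation}
Here $F$ acts on $\Hom(N,I\sA)$ by conjugation. Neither $\sigma$ nor $y_0$ depends on $y$, and $y_0$ takes values in $J\sA$ by \eqref{approx}.

We claim that $y$ can be chosen so that \eqref{psi1} holds and $\Psi(y')=0$. Multiplication and the projection $I\to I/I^2=G$ define a map
\begin{equation}\label{II}
I\otimes_RI\to I^2\oplus\Lambda^2G.
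\end{equation}
The kernel of the multiplication is $\Tor_1^R(\Z_l,I)=H_2(G,\Z_l)$, which has order $|\Lambda^2G|$. It contains $(\zeta-1)\otimes(\zeta'-1)-(\zeta'-1)\otimes(\zeta-1)$, which maps to $2\,\zeta\wedge\zeta'$. As $l$ is odd, \eqref{II} is therefore bijective.

Accordingly $\sY=\sY_1\oplus\sY_2$, compatibly with $F$ and $*$, and $\Psi=(\Psi_1,\Psi_2)$ maps onto the part where $*=-1$. So we may prescribe $\Psi_2(y)$ independently of \eqref{psi1}. Since $y_0$ takes values in $J\sA$, we have $\Psi_2(y_0)\in m_0\sY_2$. The module $\sY_2$ is a quotient of four copies of the second lattice in \eqref{defc}. Hence $\Psi_2(y_0)=(1-F)\delta$ for some $\delta\in\sY_2$. Replacing $\delta$ by $(\delta-\delta^*)/2$, we may assume $\delta^*=-\delta$.

Choose $y$ satisfying \eqref{psi1} and $\Psi_2(y)=\delta$. Then $\Psi_2(y')=0$. As $Q$ is $F$-equivariant, $u+y'=\sigma\gamma uF^{-1}$ satisfies b) together with $u$, so $\Psi_1(y')=0$ as well. The claim is proved.

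\subsubsection*{Step 4: removing the defect} Write $y'=\sum_{i,j}\la b(-),a_i\ra\lambda_{ij}a_j$ for some matrix $\lambda$ over $R$. Then
\[B_{y'}=-\sum_{i,j}\lambda_{ij}\,\bar\chi_i\otimes\chi_j.\]
This expression defines a map from matrices to $\sY$, which turns conjugate transposition into $*$. By right exactness of the tensor product, its kernel is $\mathfrak n+\mathfrak n^*$, where
\[\mathfrak n=\Bigl\{\mu\Bigm|\sum_i\bar\chi_i\mu_{ij}=0\text{ for all }j\Bigr\}.\]
Since $\Psi(y')=0$, we have $\lambda-\lambda^*=\mu_1+\mu_2^*$ with $\mu_1,\mu_2\in\mathfrak n$. The left side is skew-hermitian, so it equals $\mu-\mu^*$ with $\mu=(\mu_1-\mu_2)/2$. Replacing $\lambda$ by $\lambda-\mu$ makes it hermitian and does not change $y'$.

Let $\sigma'\in\sE$ be the map \eqref{central} attached to $-\lambda$. It fixes $H_0\oplus\sA$, and $\sigma'b=b-y'$. By \eqref{defect}, $\sigma'\sigma\gamma uF^{-1}=u$. As $\sE\subset\Gamma$, this proves c).
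\end{proof}

\section{Tate classes on $(C\times C)/G$}\label{s-surface}

Let $S=(C\times C)/G$, where $G$ acts diagonally. The action is free, and $S$ extends to a smooth projective family $(S_t)_{t\in U}$. The map $(x,y)\mapsto x-y$ gives a commutative square
\begin{equation}\label{square}
\begin{CD}
S@>f>>A\\
@VVV @VV{m_A}V\\
D\times D@>{f'}>>A.
\end{CD}
\end{equation}
Put $L=(H\otimes H)_G(-1)$. The K\"unneth formula gives a $\pi_1(U)$-equivariant map $L\to H_2(S)(-1)$, and
\begin{equation}\label{push}
f_*(x\otimes y)=-\phi(x)\wedge\phi(y).
\end{equation}
Let $L'$ be the kernel of $\pi_*\otimes\pi_*:L\to H_1(D)^{\otimes2}(-1)$. Then $L/L'$ is torsion-free and $f_*L'=0$.

\subsection{Approximation} Write $R_\Q=\Q_l\times R'$, with $R'=I_\Q$, and correspondingly $H_\Q=H_\Q^G\perp V'$. We have $V'\subset K_\Q$. The image of $Q$ in $R'$ is the symplectic form
\[Q'=c_1e\perp c_2e,\qquad c_2=c_1|G|^2,\]
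on $N_\Q$. A tensor in $(N\otimes N)(-1)$ defines an endomorphism of $N_\Q$ by the rule $x\otimes y\mapsto Q'(-,y)x$. Let $u$ be as in Theorem \ref{section}.

\begin{prop}\label{cheb} Let $\tau\in(N\otimes N)(-1)^F$, and let $w=(u\otimes u)\tau\in L$. Suppose that the endomorphism $\alpha$ defined by $\tau$ is a polynomial without constant term in a semisimple element $\beta\in\mathfrak{sp}(N_\Q,Q')$ which commutes with $F$. Then there are a closed point $t\in U$, a Frobenius element $F_t\in\Pi$ at $t$, and an element
\[w_t\in w+m^3L'\]
fixed by $F_t$. If $l$ is odd, $t$ can be chosen of degree prime to $l$.
\end{prop}

\begin{proof} Let $\gamma$ be as in Theorem \ref{section} c) if $l$ is odd, and let $\gamma=1$ if $l=2$. In both cases $\gamma w=w$. The rule $x\otimes y\mapsto\la-,y\ra x$ gives an equivariant isomorphism
\[L_\Q\iso\End(H_\Q^G)\times\End_{R'}(V'),\]
in which the second factor is $L'_\Q$. The first component $w_0$ of $w$ is fixed by $\Pi$, by Theorem \ref{section} a).

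Let $u'$ be the projection of $u$ to $V'$. By Theorem \ref{section} b), it identifies $R'\otimes N$ with an orthogonal direct summand of $V'$. For $\delta\in\End(N_\Q)$, let $\hat\delta$ act by $1\otimes\delta$ on this summand and by $0$ on its orthogonal in $H_\Q$. The second component of $w$ is $\hat\alpha$. It is a polynomial in $\hat\beta$, which is semisimple and commutes with $\gamma$. The Lie algebra $\mathfrak{sp}(N_\Q,Q')$ is spanned by the operators $Q'(-,x)x$, so $\hat\beta$ is a linear combination of the $N_{u'x}$. Each $u'x$ is isotropic. By Corollary \ref{frames} b), $\hat\beta\in\Lie\Gamma$.

For small $\epsilon\in\Z_l$, the element $\gamma_\epsilon=\gamma\exp(\epsilon\hat\beta)$ thus belongs to $\Pi$ and has the same degree as $\gamma$. Let $r$ be the order of $F$ on $G$, so that $\sigma^r$ is $R$-linear for all $\sigma\in\Pi$. Over $\bar\Q_l$, the operator $\gamma_\epsilon^r$ acts on the $\lambda$-eigenspace of $\hat\beta$ by $\exp(r\epsilon\lambda)\gamma^r$. For all but finitely many small $\epsilon$, its spectra on these eigenspaces are pairwise disjoint. The eigenprojectors of $\hat\beta$ are then polynomials in $\gamma_\epsilon^r$. Hence
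\[\hat\alpha=q(\gamma_\epsilon^r)\quad\text{on }V'\]
for some polynomial $q$, which by linear algebra may be taken over $\Q_l$.

Choose a multiple $l^a$ of $m^3$ such that $l^aL$ is torsion-free; it is then an open subgroup of $L_\Q$. Fix $\epsilon$ as above, so small that $\gamma_\epsilon w\equiv w\bmod l^aL$. For $\sigma\in\Pi$, the element
\[w(\sigma)=(w_0,q(\sigma^r))\in L_\Q\]
is fixed by $\sigma$. It depends continuously on $\sigma$, and $w(\gamma_\epsilon)$ is the image of $w$. So, for $\sigma$ close to $\gamma_\epsilon$, $w(\sigma)$ is the image of $w+w'$ with $w'\in l^aL\cap L'=l^aL'$, and $\sigma w\equiv w\bmod l^aL$. The element $(\sigma-1)(w+w')$ is torsion and lies in $l^aL$, so it is $0$.

By Chebotarev's theorem \cite[Th. 7]{serre}, Frobenius elements of closed points are dense in $\Pi$. Take for $\sigma$ such an element $F_t$. If $l$ is odd, we may also require $\deg t\equiv\deg\gamma_\epsilon=1\bmod l$.
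\end{proof}

By Lemma \ref{tate}, the image of $w_t$ in $H_2(S_t)(-1)$ is the class of some $W_t\in\Pic(S_t)\otimes\Z_l$. This gives a $1$-cycle $f_*W_t$ on $A_{k(t)}$.

\subsection{The Abel-Jacobi invariant}

\begin{lemma}\label{aj} There is a homomorphism $\rho:L'\to m^{-3}\bar M/\bar M$ with the following properties.\\
a) For $v\in\Ker\pi_*$ and $x\in H$, we have $\rho(v\otimes x)=\rho(x\otimes v)=-\kappa(v)\wedge\phi(x)$.\\
b) If $w\in L'$ in Proposition \ref{cheb}, the class of $f_*W_t$ lies in $H^1(k(t),M)$, and its image in $H^1(k(t),\bar M)\subset\bar M\otimes\Q_l/\Z_l$ is $\pm\rho(w)$.
\end{lemma}

(The formula in a) makes sense because the class of $D$ is a multiple of $z$.)

\begin{proof} We omit the twists by $-1$. By the K\"unneth formula, the image of $H_3(D\times D)$ in $M$ lies in $z\wedge T$. So does that of $H_3(S)$, by \eqref{square} and because $\bar M$ is torsion-free. The square \eqref{square} gives an equivariant diagram with exact rows
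\[\begin{CD}
H_3(S)@>>>M@>>>H_3(f)@>>>H_2(S)\\
@VVV @V{m^3}VV @VVV @VVV\\
H_3(D\times D)@>>>M@>>>H_3(f')@>>>H_2(D\times D).
\end{CD}\]
Let $w\in L'$. Since $f_*w=0$, it lifts to some $\tilde w\in H_3(f)$. The image of $\tilde w$ in $H_3(f')$ comes from $M$, and so defines an element $h(\tilde w)\in\bar M$. The class $\rho(w)$ of $m^{-3}h(\tilde w)$ modulo $\bar M$ does not depend on the lift.

a) Lift $v$ to $\tilde v\in H_2(A,C)$. We may lift $v\otimes x$ by taking the image of $\tilde v\times x\in H_3(A\times C,C\times C)$ under the difference map. The image of $\tilde v$ in $H_2(A,D)$ comes from a representative of $m^2\kappa(v)$, and $\phi_D\pi_*x=m\phi(x)$. This gives the value of $\rho(v\otimes x)$. The exchange of factors acts on \eqref{square}, covering $-1$ on $A$. It sends $v\otimes x$ to $-x\otimes v$ and acts by $-1$ on $M$. Hence $\rho(x\otimes v)=\rho(v\otimes x)$.

b) Specialise the diagram to $t$. Up to sign, the class of $f_*W_t$ in $H^1(k(t),\bar M)$ is the boundary of $w_t$ for the top row \cite[\S9]{jannsen}. It is thus represented by $(F_t-1)\tilde w_t$, whose image in $\bar M$ is $(F_t-1)m^{-3}h(\tilde w_t)$. Under \eqref{h1} this corresponds to $\rho(w_t)$. Finally $\rho(w_t)=\rho(w)$, since $m^3\rho=0$.
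\end{proof}

\section{Proof of Theorem \ref{main}}\label{s-proof}

\subsection{The minimal class}\label{s-min} Apply Theorem \ref{section} with $\psi=0$. Let $\tau$ be the tensor $\tau_{-\omega}$, placed on the first summand of $N$. It defines $\alpha=(-c_1\omega,0)$. The element $\beta=(\omega-\omega^2,0)$ is semisimple and commutes with $F$. It is skew-adjoint because $\omega^\dagger=\omega^2$. Moreover
\[\alpha=-c_1(\beta/2+\beta^2/6),\]
so Proposition \ref{cheb} applies. Since $\phi u_1=1_T$ and $-\omega-\omega^\dagger=1$, formula \eqref{push} gives
\[f_*w_t=f_*w=-z.\]

Thus $z$ is algebraic over $k(t)$. If $l$ is odd, $\deg t$ is prime to $l$, so $z$ is algebraic over $k$. If $l=2$, we replace $k$ by $k(t)$. By Lemma \ref{minimal} a) and \eqref{hs}, it remains to treat the classes in $H^1(k,M)$.

\subsection{The geometrically trivial classes} Let $\xi_0\in H^1(k,M)$. We can write $\xi_0=2\xi$ with $\xi\in H^1(k,M)$. This is clear if $l$ is odd. If $l=2$, it holds after a finite extension of $k$, by \eqref{h1}; we then make the choices of \S\ref{s-family} anew over this extension.

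The map
\[\Hom(T,\Lambda^2T)\to M,\qquad\psi\mapsto(\psi\wedge1)(\tau_1)\]
is surjective, hence so is the induced map on $H^1(k,-)$. By \eqref{h1}, there is therefore a $\psi\in\Hom(T,\Lambda^2T\otimes\Q_l/\Z_l)^F$ with $(\psi\wedge1)(\tau_1)=\xi$. Apply Theorem \ref{section} to this $\psi$. Let $\iota_1,\iota_2:T\to N$ be the two inclusions, and take
\[\tau=(\iota_2\otimes\iota_1-\iota_1\otimes\iota_2)(\tau_1).\]
It defines the endomorphism $\alpha(x_1,x_2)=(-c_2x_2,c_1x_1)$, which is skew-adjoint and semisimple and commutes with $F$. So Proposition \ref{cheb} applies with $\beta=\alpha$.

As $\tau_1$ is antisymmetric, $w$ is the sum of $(u_2\otimes u_1)(\tau_1)$ and its transpose. Hence $w\in L'$, and Lemma \ref{aj} a) shows that $\rho(w)$ is the image of $-2\xi=-\xi_0$. By Lemma \ref{aj} b), the class of $\pm f_*W_t$ and the restriction of $\xi_0$ have the same image in $H^1(k(t),\bar M)$. Their difference is algebraic by Lemma \ref{minimal} b). So $\xi_0$ is algebraic over $k(t)$, and over $k$ if $l$ is odd. \qed

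\section{Proofs of Corollaries \ref{c1}, \ref{c2} and \ref{c3}}

\begin{proof}[Proof of Corollary \ref{c1}] Choose a model of $A$ over a finite field. Parts a) and b) follow from Theorem \ref{main} by passing to the limit over finite extensions in \eqref{hs} and \eqref{h1}.

For c), we may assume $A$ principally polarised, by Zarhin's trick. Let $\mathfrak J\subset\End(A)$ be the subgroup of endomorphisms which factor through a product of Jacobians. It contains the endomorphisms $\phi_B\phi_B^\dagger$ of \S\ref{s-hom}. Since $z$ is algebraic and $\End(A)\otimes\Z_l$ embeds in $\End(T)$, we have $1\in\mathfrak J\otimes\Z_l$ for all $l\ne p$. As $\End(A)$ is finitely generated, $\mathfrak J$ contains a power of $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}] Let $Y$ be a smooth cubic threefold over an algebraically closed field of characteristic $>2$, with intermediate Jacobian $(J(Y),\theta)$. By \cite[Th. 1.3]{mboro}, $Y$ has a Chow-theoretic decomposition of the diagonal if and only if $\theta^4/4!$ is the class of an element of $CH_1(J(Y))\otimes\Z_2$. Apply Corollary \ref{c1} a) with $l=2$.
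\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}] a) We use covariant Chow motives with integral coefficients, and write $\mathbb L$ for the Lefschetz motive. After an extension of degree prime to $l$, each curve factor $B$ has a rational point, so that $h(B)=\mathbf 1\oplus h_1(B)\oplus\mathbb L$. The projector defining $h_1(B)$ is the composition of the Abel-Jacobi map $B\to J(B)$ with the normalised Poincar\'e divisor on $J(B)\times B$. So $h_1(B)$ is a direct summand of $h(J(B))$.

It follows that $h(Y)$ is a direct summand of a sum of motives $h(A)\otimes\mathbb L^i$, with $A$ an abelian variety and $i\ge0$. For such a motive, \eqref{strong} is the cycle class map in dimension $1-i$ on $A$. It is surjective for $i=0$ by Theorem \ref{main} a). For $i=1$ its target is $\Z_l\oplus(A(k)\otimes\Z_l)$, which is spanned by rational points. For $i\ge2$ its target is $0$.

b) By \cite[Th. 2.2]{ctk}, the quotient of $H^3_\nr(Y,\Q_l/\Z_l(2))$ by its maximal divisible subgroup is the torsion subgroup of the cokernel of \eqref{strong}. So $H^3_\nr(Y,\Q_l/\Z_l(2))$ is divisible by a). By \cite[Th. 3.18]{ctk}, this group is finite for any variety whose motive is of abelian type and which satisfies the Tate conjecture. This applies to $Y$, by \cite{tate1} for divisors and by a) for $1$-cycles.
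\end{proof}

\appendix

\section{Open questions}

\subsection{The prime $2$} We divided by $2$ in Proposition \ref{mono} a), and in Steps 3 and 4 of the proof of Theorem \ref{section}. For this reason we do not control the degree of the point $t$ when $l=2$.

\begin{qn} Does Theorem \ref{main} a) hold for $l=2$?
\end{qn}

\subsection{The prime $p$} Our arguments need the covering $C\to D$ to be \'etale, and they say nothing about the crystalline cycle class map considered in \cite{ss1}.

\begin{qn} Can the power of $p$ be removed from Corollary \ref{c1} c)? In other words, is every abelian variety over $\bar\F_p$ a direct factor of a product of Jacobians?
\end{qn}

\begin{thebibliography}{99}

\bibitem{beauville} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lect. Notes in Math. {\bf 1194}, Springer, 1986, 8--18.

\bibitem{bg} T. Beckmann, O. de Gaay Fortman, \emph{Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties}, Compos. Math. {\bf 159} (2023), 1188--1213.

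\bibitem{ct} J.-L. Colliot-Th\'el\`ene, \emph{Conjectures de type local-global sur l'image des groupes de Chow dans la cohomologie \'etale}, Proc. Sympos. Pure Math. {\bf 67}, AMS, 1999, 1--12.

\bibitem{ctk} J.-L. Colliot-Th\'el\`ene, B. Kahn, \emph{Cycles de codimension $2$ et $H^3$ non ramifi\'e pour les vari\'et\'es sur les corps finis}, J. K-Theory {\bf 11} (2013), 1--53.

\bibitem{cts} J.-L. Colliot-Th\'el\`ene, T. Szamuely, \emph{Autour de la conjecture de Tate \`a coefficients $\Z_\ell$ pour les vari\'et\'es sur les corps finis}, Clay Math. Proc. {\bf 9}, AMS, 2010, 83--98.

\bibitem{egs} P. Engel, O. de Gaay Fortman, S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem{jannsen} U. Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lect. Notes in Math. {\bf 1400}, Springer, 1990.

\bibitem{janssen} W. A. M. Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy groups}, Math. Ann. {\bf 266} (1983), 115--133.

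\bibitem{looijenga} E. Looijenga, \emph{Prym representations of mapping class groups}, Geom. Dedicata {\bf 64} (1997), 69--83.

\bibitem{mboro} R. Mboro, \emph{On the universal $CH_0$ group of cubic threefolds in positive characteristic}, Manuscripta Math. {\bf 154} (2017); numbering as in arXiv:1602.06767.

\bibitem{milne} J. S. Milne, \emph{Abelian varieties}, in Arithmetic geometry, Springer, 1986, 103--150.

\bibitem{oort} F. Oort, \emph{Finite group schemes, local moduli for abelian varieties, and lifting problems}, Compositio Math. {\bf 23} (1971), 265--296.

\bibitem{ss1} F. Scavia, F. Suzuki, \emph{On direct summands of products of Jacobians over arbitrary fields}, arXiv:2507.09821.

\bibitem{ss2} F. Scavia, F. Suzuki, \emph{Vanishing of degree $3$ unramified cohomology over finite fields}, arXiv:2609.36188.

\bibitem{schoen1} C. Schoen, \emph{An integral analog of the Tate conjecture for one-dimensional cycles on varieties over finite fields}, Math. Ann. {\bf 311} (1998), 493--500.

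\bibitem{schoen2} C. Schoen, \emph{On the image of the $l$-adic Abel-Jacobi map for a variety over the algebraic closure of a finite field}, J. Amer. Math. Soc. {\bf 12} (1999), 795--838.

\bibitem{serre} J.-P. Serre, \emph{Zeta and $L$ functions}, in Arithmetical algebraic geometry, Harper \& Row, 1965, 82--92.

\bibitem{tate1} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. {\bf 2} (1966), 134--144.

\bibitem{tate2} J. Tate, \emph{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'em. Bourbaki, exp. 306 (1966).

\bibitem{tate3} J. Tate, \emph{Conjectures on algebraic cycles in $l$-adic cohomology}, Proc. Sympos. Pure Math. {\bf 55} (1), AMS, 1994, 71--83.

\bibitem{totaro} B. Totaro, \emph{The integral Hodge conjecture for $3$-folds of Kodaira dimension zero}, J. Inst. Math. Jussieu {\bf 20} (2021), 1697--1717.

\bibitem{voisin-book} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge Univ. Press, 2003.

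\bibitem{voisin-cubic} C. Voisin, \emph{On the universal $CH_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. {\bf 19} (2017), 1619--1653.

\bibitem{voisin-ab} C. Voisin, \emph{Cycle classes on abelian varieties and the geometry of the Abel-Jacobi map}, arXiv:2212.03046.

\bibitem[SGA1]{sga1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lect. Notes in Math. {\bf 224}, Springer, 1971.

\bibitem[SGA7]{sga7} P. Deligne, N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lect. Notes in Math. {\bf 340}, Springer, 1973.

\end{thebibliography}

\end{document}
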